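\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\RH}{\mathrm H}
\newcommand{\RC}{\mathrm C}
\newcommand{\RU}{\mathrm U}
\newcommand{\RZ}{\mathrm Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fw}{\mathfrak w}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CD}{\mathcal D}
\newcommand{\CF}{\mathcal F}
\newcommand{\CK}{\mathcal K}
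\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CS}{\mathcal S}
\newcommand{\CT}{\mathcal T}
\newcommand{\Smod}{\mathcal S\mathrm{mod}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Img}{\operatorname{Im}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\dif}{\mathrm d}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\hot}{\mathbin{\widehat\otimes}}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prp}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{rmk}[lem]{Remark}
\numberwithin{equation}{section}

\title[Hausdorffness of nilpotent cohomology]{Hausdorffness of nilpotent cohomology spaces of Casselman--Wallach representations}
\author{Claude}
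\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $V$ be a Casselman--Wallach representation of a real reductive group $G$, and let $\fu$ be the nilpotent radical of an arbitrary parabolic subalgebra of the complexified Lie algebra of $G$. We prove that $\RH_\bullet(\fu,V)$ and $\RH^\bullet(\fu,V)$ are Hausdorff, and we compute them from the underlying Harish-Chandra module. This gives Vogan's comparison conjecture for the smooth and the distribution globalizations. We also determine the $\theta$-stable parabolic subalgebras for which Hausdorffness holds for all smooth representations.
\end{abstract}

\section{Introduction}

Let $G$ be a real reductive group in the sense of \cite[Section 2.1]{Wa}, not necessarily connected or linear. Let $\theta$ be a Cartan involution and put $K:=G^\theta$. The complexified Lie algebras of $G,K,L,\dots$ are written $\fg,\fk,\fl,\dots$, and a bar denotes conjugation of $\fg$ with respect to $\Lie(G)$.

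Let $V$ be a smooth representation of $G$ on a quasi-complete Hausdorff locally convex space, and let $\fu$ be a subalgebra of $\fg$. The standard complexes
\[
(\wedge^\bullet\fu\otimes V,\partial)\qquad\text{and}\qquad(\wedge^\bullet\fu^*\otimes V,\dif)
\]
induce topologies on $\RH_\bullet(\fu,V)$ and $\RH^\bullet(\fu,V)$. These are Hausdorff exactly when $\partial$ and $\dif$ have closed images.

A Harish-Chandra module is a $(\fg,K)$-module of finite length. Such a module $M$ has a minimal, a Casselman--Wallach, a distribution and a maximal globalization, written $M^{\min}$, $M^\infty$, $M^{-\infty}$ and $M^{\max}$. Let $\fq$ be a $\theta$-stable parabolic subalgebra of $\fg$ with nilpotent radical $\fu$, and let $L:=N_G(\fq)$. Vogan \cite[Conjecture 10.3]{Vo} conjectured that $\RH^\bullet(\fu,M^\alpha)$ is Hausdorff and that
\begin{equation}\label{eq:vogan}
\RH^\bullet(\fu,M^\alpha)\cong\RH^\bullet(\fu,M)^\alpha,\qquad \alpha\in\{\min,\infty,-\infty,\max\},
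\end{equation}
as representations of $L$.

The case $\alpha=\min$ is due to Hecht and Taylor \cite{HT93} for Borel subalgebras and to Bratten \cite{Br98} in general. Bratten and Corti \cite{BC} deduced the case $\alpha=\max$. To our knowledge the cases $\alpha=\pm\infty$ have remained open. As a step towards them, Januszewski, Sun and Ying \cite[Theorem 1.1]{JSY} proved that, for compact $G$ and any smooth representation $V$, the $\fu$-homology and $\fu$-cohomology are Hausdorff and the boundaries are equivariantly complemented in the cycles. They asked what happens for noncompact groups.

For \emph{real} parabolic subalgebras, the analogue of \eqref{eq:vogan} with $\alpha=\infty$ goes back to unpublished work of Casselman. Proofs for minimal parabolic subalgebras were given by Hecht and Taylor \cite{HT98} and by Li, Liu and Yu \cite{LLY}; see also Bunke and Olbrich \cite{BO} and the survey \cite{Br08}. Xiao and Yu \cite{XY} have recently given a proof for all real parabolic subalgebras of linear groups, and they report another one by Xue.

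We treat all parabolic subalgebras at once. Let $\fq\subset\fg$ be any parabolic subalgebra, with nilpotent radical $\fu$ and Levi factor $\fm:=\fq\cap\theta(\ov\fq)$. Call $\fq$ \emph{special} if it contains a Cartan subalgebra $\fh$ with $\fh=\theta(\fh)=\ov\fh$, and \emph{very special} if moreover $\fm=\ov\fm$. Every parabolic subalgebra is $G$-conjugate to a special one \cite{Ma}. The very special ones include the $\theta$-stable ones, the real ones, and the special Borel subalgebras.

For special $\fq$, let $\xi\in\fh$ be the sum of the coroots of the roots in $\fu$. Then $\theta(\xi)=-\ov\xi$. Put
\[
L:=Z_G(\xi)=N_G(\fq)\cap N_G(\fm),\qquad K_L:=K\cap L,\qquad \tau:=\ov\xi-\xi.
\]
The group $L$ is real reductive, with $\fl=\fm\cap\ov\fm$. The element $\sqrt{-1}\,\tau$ lies in $\Lie(K_L)$ and generates a compact central subgroup of $L$. A subscript $\mu\in\mathbb Q$ denotes the $\mu$-eigenspace of $\tau$.

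\begin{thm}\label{main}
Let $M$ be a Harish-Chandra module and let $\fq$ be a parabolic subalgebra of $\fg$.

\noindent
(a) The $\fu$-homology and the $\fu$-cohomology of $M^\infty$ and of $M^{-\infty}$ are Hausdorff.

\noindent
(b) Suppose that $\fq$ is special. Then every $\RH_i(\fu,M)_\mu$ is a Harish-Chandra module for $L$, and the inclusion $M\subset M^\infty$ induces an isomorphism
\[
\RH_i(\fu,M^\infty)\cong\prod_{\mu}\bigl(\RH_i(\fu,M)_\mu\bigr)^\infty
\]
of Fr\'echet representations of $L$.

\noindent
(c) Suppose that $\fq$ is very special. Then $\RH_i(\fu,M^\infty)\cong\RH_i(\fu,M)^\infty$, and the inclusion $\Img\partial\hookrightarrow\Ker\partial$ in $\wedge^\bullet\fu\otimes M^\infty$ has a continuous $K_L$-equivariant splitting which preserves degrees.

\noindent
Parts (b) and (c) also hold for cohomology.
\end{thm}

\begin{cor}\label{cor:vogan}
Vogan's conjecture \eqref{eq:vogan} holds for $\alpha=\infty$ and for $\alpha=-\infty$.
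\end{cor}

Some restriction on the representation is necessary. The next theorem answers the question of \cite{JSY} about arbitrary smooth representations.

\begin{thm}\label{sharp}
For a $\theta$-stable parabolic subalgebra $\fq$, the following are equivalent.
\begin{enumerate}
\item $\fu\subset\fk$.
\item $\RH^\bullet(\fu,V)$ is Hausdorff for every smooth representation $V$ of $G$.
\item $\RH^1(\fu,V)$ is Hausdorff for every smooth Fr\'echet representation $V$ of moderate growth with the infinitesimal character of the trivial representation.
\end{enumerate}
\end{thm}

In Section \ref{sec:borel} we treat Borel subalgebras. As in \cite{HT98}, we compare $M^\infty$ with $M^{\min}$; our tool for this is Kashiwara's theorem on regular holonomic systems. In Section \ref{sec:loc} we show that a complex of representations of moderate growth is exact as soon as its homology with respect to the nilpotent radicals of all Borel subalgebras vanishes. This yields a criterion for the homology of a complex to be Casselman--Wallach. In Section \ref{sec:proof} we apply the criterion to $L$, and we reach parabolic subalgebras that are not very special by a completion argument. Theorem \ref{sharp} is proved in Section \ref{sec:sharp}.

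Several ideas come from elsewhere. Section \ref{sec:loc} uses the localization of Beilinson and Bernstein \cite{BB}, in the spirit of \cite{HT90,KS}, and the filtration of Schwartz functions by orbits, as in \cite{CHM,CS}. Truncated enveloping algebras and products of globalized weight spaces appear in the work on Casselman--Jacquet modules in \cite{CWYZ,XY}. We do not use the known comparison theorems for $M^\infty$, so part (c) also reproves the real case.

\begin{rmk}
One cannot replace $K_L$ by $L$ in (c). For a real Borel subalgebra of $\SL_2(\R)$ and an infinite-dimensional irreducible unitary $M$, the space $\RH_0(\fu,M^\infty)$ is nonzero and finite-dimensional, whereas the split torus has no eigenvector in $M^\infty$.

We do not treat $M^{\min}$ and $M^{\max}$ when $\fq$ is not very special. Nor do we decide whether the higher terms of the spectral sequence considered in \cite{JSY} are Hausdorff.
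\end{rmk}

\section{Smooth representations of moderate growth}\label{sec:prelim}

Complexes are graded homologically unless they are Lie algebra cochain complexes or Dolbeault complexes. We write $\hot$ for the completed projective tensor product. The following facts are standard.

\begin{lem}\label{lem:frechet}
(a) If a continuous map of complexes of Fr\'echet spaces is bijective on $\RH_i$, then it is a homeomorphism on $\RH_i$.

\noindent
(b) A finite-dimensional homology space of a complex of Fr\'echet spaces is Hausdorff.

\noindent
(c) An exact sequence $W_1\to W_2\to W_3$ of Fr\'echet spaces remains exact after applying $\hot\,W_0$, if the Fr\'echet space $W_0$ is nuclear or if all of $W_1,W_2,W_3$ are nuclear.

\noindent
(d) For a tower of complexes $Y^{(k)}$ with surjective transition maps, there is an exact sequence
\[
0\to{\varprojlim}^1\,\RH_{i+1}(Y^{(k)})\to\RH_i(\varprojlim Y^{(k)})\to\varprojlim\RH_i(Y^{(k)})\to0.
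\]
\end{lem}

Parts (a) and (b) follow from the open mapping theorem. Part (c) holds because the projective tensor product preserves surjections, the injective one preserves kernels, and here the two agree. Part (d) is Milnor's sequence.

If $Y$ is a module or a complex of modules over a Lie algebra $\fc$, we write $\RC(\fc,Y)$ for the total complex of $\wedge^\bullet\fc\otimes Y$, and $\RH_i(\fc,Y)$ for its homology. For a subalgebra $\fc'\subset\fc$, the \emph{Hochschild--Serre filtration} of $\RC(\fc,Y)$ is finite, and its graded pieces are shifts of
\[
\RC\bigl(\fc',\wedge^p(\fc/\fc')\otimes Y\bigr).
\]
There is a dual filtration on cochains. If $\fc$ is nilpotent of dimension $d$, then Poincar\'e duality identifies the cochain complex of $Y$ with $\RC_{d-\bullet}(\fc,Y)\otimes\wedge^d\fc^*$. We therefore pass freely between homology and cohomology.

Write $\RZ(\fg)$ for the center of the enveloping algebra $\RU(\fg)$. A module is \emph{$\RZ(\fg)$-finite} if an ideal of finite codimension in $\RZ(\fg)$ annihilates it. By the Casselman--Osborne lemma \cite{CO}, the $\fu$-homology and $\fu$-cohomology of such a module are $\RZ(\fm)$-finite.

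Let $\Smod_G$ be the category of smooth Fr\'echet representations of $G$ of moderate growth. An object $V$ is \emph{Casselman--Wallach} if its space $V_K$ of $K$-finite vectors is a Harish-Chandra module. The functor $V\mapsto V_K$ is an equivalence from such representations to Harish-Chandra modules, with inverse $M\mapsto M^\infty$. The inverse is exact, and all morphisms have closed image \cite{Ca}, \cite[Chapter 11]{Wa}.

Let $G_s$ be the connected subgroup of $G$ with Lie algebra $[\Lie(G),\Lie(G)]$. It is semisimple with finite center. A $(\fg,K)$-module is a Harish-Chandra module if and only if its restriction to $G_s$ is one, and the two Casselman--Wallach globalizations then agree. This will let us replace $G$ by $G_s$. In the rest of this section we assume that $G=G_s$. Then $G$ is an almost linear Nash group, and we use Schwartz spaces as in \cite{AG08,CS}.

Fix an Iwasawa decomposition $G=SK$ with $S=AN$, and let $P=K_P\ltimes S$ be the minimal parabolic subgroup, where $K_P:=Z_K(A)$. For a finite-dimensional representation $E$ of $P$, put
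\[
I(E):=\{f\in C^\infty(G,E): f(gp)=p^{-1}f(g)\text{ for all }g\in G,\ p\in P\}.
\]
We call $I(E)$ a principal series. By Casselman's subrepresentation theorem, every Harish-Chandra module embeds into some $I(E)_K$; see \cite[Section 4.2]{Wa}.

For an almost linear Nash group $H$ and a Fr\'echet space $W_0$, call $\CS(H,W_0)=\CS(H)\hot W_0$, with the action by left translations, a \emph{free} representation. For $W\in\Smod_H$, the map
\[
\CS(H,W)\to W,\qquad\phi\mapsto\int_H h\cdot\phi(h)\,\dif h,
\]
is a functorial equivariant surjection. Here and below, Haar measures are left invariant. Iterating on kernels gives functorial free resolutions. Hence every bounded complex in $\Smod_H$ receives a surjective quasi-isomorphism from a bounded below complex of free representations.

\begin{lem}\label{lem:free}
Let $H$ be $S$ or a unipotent Nash group, and let $E\in\Smod_H$ be finite-dimensional. Then $\phi\mapsto\int_Hh^{-1}\phi(h)\,\dif h$ defines a quasi-isomorphism
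\[
\RC\bigl(\Lie(H)_\C,E\otimes\CS(H,W_0)\bigr)\to E\otimes W_0,
\]
where the target is placed in degree $0$.
\end{lem}

\begin{proof}
Replacing $\phi(h)$ by $h^{-1}\phi(h)$, we may assume that $E$ is trivial. By Lemma \ref{lem:frechet}(c) we may assume that $W_0=\C$. Contraction with a left invariant volume form identifies the complex with the Schwartz de Rham complex of $H$, in reversed degrees. Since $H$ is Nash diffeomorphic to $\R^n$, this is the $n$-th completed tensor power of $\CS(\R)\xrightarrow{\dif/\dif x}\CS(\R)$. The latter map is injective, with image the kernel of the integral.
\end{proof}

\section{Regular holonomic systems and $\fn$-cohomology}\label{sec:borel}

The aim of this section is the following theorem.

\begin{thm}\label{thm:borel}
Let $\fn$ be the nilpotent radical of a special Borel subalgebra $\fb$. For every Harish-Chandra module $M$, the map $\RH_\bullet(\fn,M)\to\RH_\bullet(\fn,M^\infty)$ is bijective.
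\end{thm}

We may assume that $G=G_s$. We quote three results.

\begin{thm}[\cite{HT93,Br98}; see also {\cite[Section 6]{Br08}}]\label{thm:min}
Let $M$ be a Harish-Chandra module.

\noindent
(a) If $\fq$ is very special, then $\RH_i(\fu,M)$ is a Harish-Chandra module for $L$.

\noindent
(b) If $\fn$ is the nilpotent radical of a special Borel subalgebra, then the map $\RH_i(\fn,M)\to\RH_i(\fn,M^{\min})$ is bijective.
\end{thm}

\begin{thm}[{\cite[Section 8]{Ka}}]\label{thm:kashiwara}
Let $\mathbf X$ be a complexification of a real analytic manifold $X$. Let $\CM$ be a bounded complex of $\CD_{\mathbf X}$-modules with regular holonomic homology. Then the inclusion of real analytic functions into smooth functions induces an isomorphism
\[
\mathrm R\mathcal Hom_{\CD}(\CM|_X,\mathcal C^\omega_X)\xrightarrow{\ \sim\ }\mathrm R\mathcal Hom_{\CD}(\CM|_X,\mathcal C^\infty_X).
\]
\end{thm}

Let a connected complex algebraic group $\mathbf H$ act on a smooth variety $\mathbf X$, and let $\chi$ be a character of its Lie algebra. A weakly equivariant $\CD_{\mathbf X}$-module is \emph{$\chi$-twisted equivariant} if the action of the Lie algebra by vector fields and the differential of the group action differ by $\chi$.

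\begin{thm}[{\cite{Ho}; for $\chi=0$ see \cite[Theorem 11.6.1]{HTT}}]\label{thm:hotta}
Suppose that $\mathbf H$ has finitely many orbits in $\mathbf X$, and that the invariant rank one connection on $\mathbf H$ defined by $\chi$ is regular. Then every coherent $\chi$-twisted equivariant $\CD_{\mathbf X}$-module is regular holonomic.
\end{thm}

Let $\fb'$ be a Borel subalgebra of $\fg$ contained in $\fp$, and put $\fb_2:=\fb\times\fb'$. The algebra $\fg\times\fg$ acts on germs of functions on $G$ by differentiating left and right translations.

\begin{lem}\label{lem:germs}
For every $g\in G$ and every finite-dimensional $\fb_2$-module $F$, the map
\[
\RH^\bullet(\fb_2,\mathcal C^\omega_{G,g}\otimes F)\to\RH^\bullet(\fb_2,\mathcal C^\infty_{G,g}\otimes F)
\]
is bijective.
\end{lem}

\begin{proof}
By Lie's theorem we may assume that $F=\C_{-\chi}$ for a character $\chi$. Let $\mathbf G$ be the complex adjoint group of $\fg$. Near $g$, the adjoint map identifies $\mathbf G$ with a complexification of $G$. The group $\mathbf B_2\subset\mathbf G\times\mathbf G$ with Lie algebra $\fb_2$ has finitely many orbits in $\mathbf G$, by the Bruhat decomposition.

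Induce the standard free resolution of $\C_\chi$ from $\RU(\fb_2)$ to $\CD_{\mathbf G}$. This gives a complex
\[
\CM=\CD_{\mathbf G}\otimes\wedge^\bullet\fb_2
\]
of free modules such that $\mathcal Hom_\CD(\CM,\CF)$ is the $\fb_2$-cochain complex of $\CF\otimes\C_{-\chi}$. The group $\mathbf B_2$ acts on $\CM$ by conjugation on both factors. For $Z\in\fb_2$, the differential of this action differs from left multiplication by $Z-\chi(Z)$ by the operator
\[
D\otimes\omega\mapsto-D\,(Z-\chi(Z))\otimes\omega+D\otimes\operatorname{ad}(Z)\omega,
\]
which is null-homotopic by Cartan's formula. So the homology sheaves of $\CM$ are coherent and $\chi$-twisted equivariant.

The character $\chi$ vanishes on the nilpotent radical of $\fb_2$. The associated connection is therefore pulled back from a connection $\dif+\sum_jc_j\,\dif t_j/t_j$ on a torus, and it is regular. Theorems \ref{thm:hotta} and \ref{thm:kashiwara} now give the lemma.
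\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:borel}]
Suppose first that $M=I(E)_K$. Let $\mathcal E^\omega\subset\mathcal E^\infty$ be the sheaves of analytic and of smooth sections of the bundle $G\times_PE$ over $G/P$. Their spaces of global sections are $M^{\min}$ and $M^\infty$, since $M^{\min}$ is the space of analytic vectors in any Banach globalization \cite{Sc,KS}.

Let $\chi$ be a character of $\fb$ and let $*\in\{\omega,\infty\}$. By the Poincar\'e lemma along the fibers of $G\to G/P$, the $\fp$-cohomology of $\mathcal C^*_{G,g}\otimes E$ is the stalk $\mathcal E^*_{gP}$, placed in degree $0$. Thus
\[
\RH^\bullet(\fb,\mathcal E^*_{gP}\otimes\C_\chi)=\RH^\bullet(\fb\times\fp,\mathcal C^*_{G,g}\otimes\C_\chi\otimes E).
\]
By Lemma \ref{lem:germs} and the Hochschild--Serre filtration for $\fb_2\subset\fb\times\fp$, the right hand side is the same for both values of $*$. So
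\[
\wedge^\bullet\fb^*\otimes\mathcal E^\omega\otimes\C_\chi\to\wedge^\bullet\fb^*\otimes\mathcal E^\infty\otimes\C_\chi
\]
is a quasi-isomorphism of complexes of sheaves. All these sheaves are acyclic on $G/P$; in the analytic case this is the theorem of Cartan and Grauert. With $Q:=M^\infty/M^{\min}$, we obtain $\RH^\bullet(\fb,Q\otimes\C_\chi)=0$ for all $\chi$.

Suppose that $\RH^i(\fn,Q)\neq0$, with $i$ minimal. Since $Q$ is $\RZ(\fg)$-finite, the Casselman--Osborne lemma shows that $\fb/\fn$ has an eigenvector in $\RH^i(\fn,Q)$. For a suitable $\chi$ we then have
\[
\RH^i(\fb,Q\otimes\C_\chi)=\bigl(\RH^i(\fn,Q)\otimes\C_\chi\bigr)^{\fb/\fn}\neq0,
\]
a contradiction. Hence $\RH^\bullet(\fn,Q)=0$. By Theorem \ref{thm:min}(b), $\RH^\bullet(\fn,M^\infty/M)=0$.

For general $M$, choose an exact sequence $0\to M\to I(E)_K\to M_1\to0$. The functor $M\mapsto M^\infty/M$ is exact, so
\[
\RH^i(\fn,M^\infty/M)\cong\RH^{i-1}(\fn,M_1^\infty/M_1).
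\]
By induction on $i$, these spaces vanish for all $M$.
\end{proof}

\section{Localization on the flag variety}\label{sec:loc}

Let $\CB$ be the variety of Borel subalgebras of $\fg$, and let $\fn_x$ be the nilpotent radical of $x\in\CB$. The next theorem is where moderate growth plays its main role.

\begin{thm}\label{thm:vanishing}
Suppose that $G=G_s$. Let $Y$ be a complex in $\Smod_G$ with $\RH_i(Y)=0$ for large $i$, and let $a$ be an integer. If $\RH_i(\fn_x,Y)=0$ for all $i>a$ and all special $x\in\CB$, then $\RH_i(Y)=0$ for all $i>a$.
\end{thm}

We first pass from single points to families. Choose an idempotent $e\in C^\infty(\CB)\otimes\End(\wedge^\bullet\fg)$ such that $e(x)$ is a degree-preserving projection onto $\wedge^\bullet\fn_x$. For a nuclear Fr\'echet $C^\infty(\CB)$-module $\CF$, put
\[
\CK(\CF):=e\bigl(\CF\hot\RC(\fg,Y)\bigr).
\]
This is a subcomplex of $\CF\hot\RC(\fg,Y)$. Indeed, each $\fn_x$ is a subalgebra, so $(1-e)\partial e=0$ in $C^\infty(\CB)\otimes\End(\wedge^\bullet\fg)\otimes\RU(\fg)$. Call $\CF$ \emph{good} if $\CK(\CF)$ is exact in all degrees $>a$.

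\begin{lem}\label{lem:good}
Under the hypotheses of Theorem \ref{thm:vanishing}, the module $C^\infty(\CB)$ is good.
\end{lem}

\begin{proof}
The functor $\CK$ is exact by Lemma \ref{lem:frechet}(c), and it commutes with countable products. Hence goodness passes to direct summands, to extensions and, by Lemma \ref{lem:frechet}(d), to limits of towers with surjective transition maps.

The group $G$ has finitely many orbits in $\CB$, and each contains a special point \cite{Ma}. Let $O$ be the orbit of a special point $x$. Suppose that $U\subset O$ is open and semialgebraic, and that there is a Nash map $s:U\to G$ with $s(y)x=y$ for all $y\in U$. The complex $\CK(\CS(U))$ consists of the Schwartz functions $\phi:U\to\RC(\fg,Y)$ with $\phi(y)\in\RC(\fn_y,Y)$. The group $G$ acts on $\RC(\fg,Y)$ by chain maps, smoothly and with moderate growth. Therefore $\phi(y)\mapsto s(y)^{-1}\phi(y)$ preserves Schwartz functions and defines an isomorphism
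\[
\CK(\CS(U))\cong\CS(U)\hot\RC(\fn_x,Y).
\]
By Lemma \ref{lem:frechet}(c), $\CS(U)$ is good.

The orbit $O$ has a finite cover by such sets $U$ \cite[Theorem 2.4.3]{AG10}. Let $\mathcal V$ be a $G$-equivariant Nash vector bundle over $O$; it is trivialized over $U$ by $s$. A tempered partition of unity \cite[Section 5.2]{AG08} exhibits the space $\CS(O,\mathcal V)$ of Schwartz sections as a direct summand of a finite sum of modules $\CS(U)$. So $\CS(O,\mathcal V)$ is good.

Finally, number the orbits so that each $U_j:=O_1\cup\dots\cup O_j$ is open, and put $U_0:=\emptyset$. By Borel's lemma \cite[Propositions 8.2 and 8.3]{CS}, the quotient $\CS(U_j)/\CS(U_{j-1})$ is complete for the filtration by order of vanishing along $O_j$. The graded pieces are the spaces $\CS(O_j,\mathcal V)$, where $\mathcal V$ runs over the symmetric powers of the complexified conormal bundle of $O_j$. Thus each of these quotients is good, and so is $\CS(\CB)=C^\infty(\CB)$.
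\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
Let $\CA^q$ be the space of smooth $(0,q)$-forms on $\CB$. It is a direct summand of a finite free $C^\infty(\CB)$-module, so it is good. The spaces $\fn_x$ form a holomorphic subbundle $\CN$ of $\CB\times\fg$. Hence $\ov\partial$ makes $\CK(\CA^\bullet)$ a double complex. Let $\CT$ be its total complex, so that
\[
\CT_i=\bigoplus_{p+j-q=i}\CA^q(\wedge^p\CN)\hot Y_j .
\]
Filtering by $q$, we see that $\RH_i(\CT)=0$ for $i>a$.

Now filter by $p$. The graded pieces are the complexes $\CA^\bullet(\wedge^p\CN)\hot Y$. The Killing form identifies $\wedge^p\CN$ with the bundle $\Omega^p$ of holomorphic $p$-forms, and $\RH^q(\CB,\Omega^p)=0$ for $q\neq p$. By Hodge theory, the Dolbeault complex of $\Omega^p$ is continuously homotopy equivalent to its finite-dimensional cohomology. So the homology of the $p$-th graded piece in total degree $i$ is
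\[
\RH^p(\CB,\Omega^p)\otimes\RH_i(Y).
\]
The piece with $p=0$ is a subcomplex $\CT'$ of $\CT$, and $\RH_i(\CT')=\RH_i(Y)$.

If $Y$ is not exact, let $m$ be maximal with $\RH_m(Y)\neq0$. Then $\RH_{m+1}(\CT/\CT')=0$, so $\RH_m(Y)$ injects into $\RH_m(\CT)$. Hence $m\leq a$.
\end{proof}

We can now prove the criterion. Here $G$ is again an arbitrary real reductive group.

\begin{thm}\label{thm:criterion}
Let $X$ be a bounded complex of $(\fg,K)$-modules whose homology consists of Harish-Chandra modules. Let $Y$ be a bounded complex in $\Smod_G$, and let $f:X\to Y_K$ be a map of complexes of $(\fg,K)$-modules. Suppose that
\[
\RH_\bullet(\fn_x,X)\to\RH_\bullet(\fn_x,Y)
\]
is bijective for every special $x\in\CB$. Then $\RH_i(Y)$ is Hausdorff, and $f$ induces an isomorphism $\RH_i(X)^\infty\cong\RH_i(Y)$, for every $i$.
\end{thm}

\begin{proof}
We may assume that $G=G_s$.

\emph{Step 1: resolutions.} Choose a quasi-isomorphism $X'\to X$, where $X'$ is bounded below and each term has the form $\RU(\fg)\otimes_{\RU(\fk)}\sigma$ for a finite-dimensional representation $\sigma$ of $K$. This is possible because these modules are projective and $\RU(\fg)$ is Noetherian. Choose also a surjective quasi-isomorphism $Y'\to Y$, where $Y'$ is a bounded below complex of free representations. Applying the isotypic projections, we see that $Y'_K\to Y_K$ is a surjective quasi-isomorphism too. So $f$ lifts to $X'\to Y'_K$. By Lemma \ref{lem:frechet}(a), we may replace $X$ and $Y$ by $X'$ and $Y'$. The complexes are now only bounded below, but their homology is bounded.

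\emph{Step 2: maps to principal series.} We claim that, for every bounded complex $J$ of principal series, the map
\begin{equation}\label{eq:hom}
f^*:\Hom_G(Y,J)\to\Hom_{\fg,K}(X,J_K)
\end{equation}
of Hom complexes is a quasi-isomorphism. It suffices to treat $J=I(E)$.

For a term $W$ of $X$ or of $Y$, put $W_E:=\RH_0(\fs,E^*\otimes W)^{K_P}$. The terms of $X$ are free of finite rank over $\RU(\fs)$, and the terms of $Y$ are free representations of $S$. Together with Lemma \ref{lem:free}, this shows that $\RH_i(\fs,E^*\otimes W)=0$ for $i>0$, that the terms of $X_E$ are finite-dimensional, and that those of $Y_E$ are Fr\'echet. By Frobenius reciprocity, \eqref{eq:hom} is the continuous dual of $X_E\to Y_E$. If the latter map is a quasi-isomorphism, then $Y_E$ has closed images by Lemma \ref{lem:frechet}(b), and the claim follows from the Hahn--Banach theorem.

It therefore suffices to show that $\RC(\fs,E^*\otimes Q)^{K_P}$ is exact, where $Q:=\Cone(f)$. We may assume that $E$ is irreducible, so that $N$ acts trivially on it. Let $\fn_P$ be the complexified Lie algebra of $N$. Filtering by the degree in $\wedge^\bullet\fa$, we are reduced to showing that every $K_P^\circ$-isotypic component of $\RC(\fn_P,Q)$ is exact.

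Such a component has the form $\sigma\otimes Q_\sigma$, where $\sigma$ is irreducible and $Q_\sigma$ is a complex of vector spaces. It is a direct summand of $\RC(\fn_P,Q)$ as a complex of $\fk_P$-modules. Let $\fn'$ be the nilpotent radical of a Borel subalgebra of $\fk_P$. Then $\fn'\oplus\fn_P$ is the nilpotent radical of a special Borel subalgebra of $\fg$. By hypothesis,
\[
\RC(\fn',\RC(\fn_P,Q))=\RC(\fn'\oplus\fn_P,Q)
\]
is exact. Hence $\RH_\bullet(\fn',\sigma)\otimes\RH_\bullet(Q_\sigma)=0$. Since $\RH_0(\fn',\sigma)\neq0$, the complex $Q_\sigma$ is exact. This proves the claim.

\emph{Step 3: approximation of $X$.} We claim that for every integer $m$ there are a bounded complex $J$ of principal series, concentrated in degrees $\geq m$, and a chain map $\psi:X\to J_K$ with
\begin{equation}\label{eq:cone}
\RH_i(\Cone(\psi))=0\qquad(i>m).
\end{equation}
For large $m$, take $J=0$. Given $J$ and $\psi$ for $m$, put $D:=\Cone(\psi)$, so that $D_m=X_{m-1}\oplus(J_m)_K$. The Harish-Chandra module $\RH_m(D)$ is contained in the finitely generated module $W:=D_m/\partial D_{m+1}$.

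Let $\mathcal I\subset\RZ(\fg)$ be an ideal of finite codimension that annihilates $\RH_m(D)$. The Artin--Rees lemma applies to the centrally generated ideal $\mathcal I\,\RU(\fg)$, and gives $\mathcal I^kW\cap\RH_m(D)=0$ for large $k$. The module $W/\mathcal I^kW$ is finitely generated and $\RZ(\fg)$-finite, so it is a Harish-Chandra module. We thus obtain a map $\eta:W\to I(E)_K$ which is injective on $\RH_m(D)$.

Put $J_{m-1}:=I(E)$. The two components of $\eta$ define $\psi_{m-1}$ and a map $(J_m)_K\to(J_{m-1})_K$, which extends to $J_m$ by the Casselman--Wallach theorem. The relation $\eta\partial=0$ says that the enlarged $J$ is a complex and that the enlarged $\psi$ is a chain map. The new cone is exact in degrees $\geq m$. The claim follows by descending induction.

\emph{Step 4: conclusion.} Fix $i$, and take $J$ and $\psi$ as in Step 3 with $m+\dim\CB<i$. By Step 2, after changing $\psi$ by a homotopy, we have $\psi=\Psi\circ f$ for a chain map $\Psi:Y\to J$ in $\Smod_G$.

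Let $x\in\CB$ be special. The map $\Cone(\psi)\to\Cone(\Psi)$ is bijective on $\fn_x$-homology, by the hypothesis on $f$ and by Theorem \ref{thm:borel} for the terms of $J$. In view of \eqref{eq:cone},
\[
\RH_j(\fn_x,\Cone(\Psi))=0\qquad(j>m+\dim\CB).
\]
By Theorem \ref{thm:vanishing}, $\Cone(\Psi)$ is exact in the same degrees. So $\Psi:\RH_i(Y)\to\RH_i(J)$ is bijective, and it is a homeomorphism by Lemma \ref{lem:frechet}(a). Finally, $\RH_i(J)=\RH_i(J_K)^\infty$ by the Casselman--Wallach theorem, and $\psi$ identifies $\RH_i(X)$ with $\RH_i(J_K)$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Let $\fq$ be a special parabolic subalgebra, and let $\xi$, $\tau$ and $L$ be as in the introduction. The commuting operators $\operatorname{ad}\xi$ and $\operatorname{ad}\ov\xi$ have integer eigenvalues. Let $\fg_{a,b}$ be the joint eigenspace with eigenvalues $a$ and $b$. Then
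\[
\ov{\fg_{a,b}}=\fg_{b,a},\qquad\theta(\fg_{a,b})=\fg_{-b,-a},\qquad\fl=\fg_{0,0},\qquad\fu=\bigoplus_{a>0}\fg_{a,b},
\]
and $\tau$ acts on $\fg_{a,b}$ by $b-a$. Put
\[
\fv:=\bigoplus_{b>0}\fg_{0,b},\qquad\fv^-:=\bigoplus_{b<0}\fg_{0,b},\qquad\wt\fu:=\fv\oplus\fu.
\]
Then $\fm=\fv^-\oplus\fl\oplus\fv$, and $\fl\oplus\wt\fu$ is a very special parabolic subalgebra with nilpotent radical $\wt\fu$. The subalgebra $\fq$ is very special if and only if $\fv=0$.

For an integer $k\geq1$, let $\RU(\fv)_{\geq k}$ be the sum of the eigenspaces of $\tau$ in $\RU(\fv)$ with eigenvalue at least $k$. This is an ideal of finite codimension. Put
\[
F_k:=\RU(\fv)/\RU(\fv)_{\geq k}.
\]
The group $L$ acts on $F_k$ by the adjoint action, and $\wt\fu$ acts by left multiplication through $\wt\fu/\fu=\fv$. For a $\fg$-module $W$ there are compatible chain maps
\[
\iota_k:\RC(\fu,W)\to\RC(\wt\fu,F_k\otimes W),\qquad\omega\otimes w\mapsto\omega\otimes1\otimes w .
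\]

\begin{prp}\label{prp:level}
The space $\RH_i(\wt\fu,F_k\otimes M)$ is a Harish-Chandra module for $L$, and
\[
\RH_i(\wt\fu,F_k\otimes M^\infty)\cong\RH_i(\wt\fu,F_k\otimes M)^\infty
\]
as topological representations of $L$.
\end{prp}

\begin{proof}
The module $F_k$ has an $L$-stable filtration on whose quotients $\wt\fu$ acts trivially. So the first assertion follows from Theorem \ref{thm:min}(a).

For the second, we apply Theorem \ref{thm:criterion} to the group $L$ and the inclusion
\[
\RC(\wt\fu,F_k\otimes M)\subset\RC(\wt\fu,F_k\otimes M^\infty).
\]
Let $\fn'$ be the nilpotent radical of a special Borel subalgebra of $\fl$. Then $\fn:=\fn'\oplus\wt\fu$ is the nilpotent radical of a special Borel subalgebra of $\fg$, and $\RC(\fn',\RC(\wt\fu,\,\cdot\,))=\RC(\fn,\,\cdot\,)$. Since $F_k$ is an iterated extension of trivial $\fn$-modules, the hypothesis of Theorem \ref{thm:criterion} follows from Theorem \ref{thm:borel}.
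\end{proof}

If $\fq$ is very special, then $F_k=\C$, and this already gives the isomorphism in Theorem \ref{main}(c). For general $\fq$ we need two more lemmas.

\begin{lem}\label{lem:stable}
Given $\mu$, the map $\iota_k:\RH_\bullet(\fu,M)_\mu\to\RH_\bullet(\wt\fu,F_k\otimes M)_\mu$ is bijective for all large $k$.
\end{lem}

\begin{proof}
We first show that the eigenvalues of $\tau$ on the $\fm$-module $W:=\RH_\bullet(\fu,M)$ are bounded below. Applying the Casselman--Osborne lemma twice, we see that the space $W^{\fv^-}$ of invariants is $\RZ(\fl)$-finite. So $\tau$ has finitely many eigenvalues on it. Let $\mu_0$ be a lower bound for them.

If $Z\in\fv^-$, then $\theta(Z)\in\fu$, so $Z$ acts on $W$ in the same way as $Z+\theta(Z)\in\fk\cap\fq$. The algebra $\fk\cap\fq$ acts locally finitely on $\RC(\fu,M)$. Hence $\RU(\fv^-)w$ is finite-dimensional for every $w\in W$. If $0\neq w\in W_\nu$, then an eigenvector of $\tau$ in $\RU(\fv^-)w$ with the least eigenvalue is $\fv^-$-invariant. Thus $\nu\geq\mu_0$.

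For a $\fv$-module $F$ there is a spectral sequence
\[
\RH_\bullet(\fv,F\otimes W)\Rightarrow\RH_\bullet(\wt\fu,F\otimes M).
\]
For $F=\RU(\fv)$, it shows that $\omega\otimes v\mapsto\omega\otimes1\otimes v$ identifies $W$ with $\RH_\bullet(\wt\fu,\RU(\fv)\otimes M)$. For $F=\RU(\fv)_{\geq k}$, it shows that all eigenvalues of $\tau$ on $\RH_\bullet(\wt\fu,F\otimes M)$ are at least $k+\mu_0$. The lemma follows, for $k>\mu-\mu_0$, from the long exact sequence.
\end{proof}

\begin{lem}\label{lem:complete}
For every $V\in\Smod_G$, the maps $\iota_k$ define a quasi-isomorphism
\[
\RC(\fu,V)\to\varprojlim_k\RC(\wt\fu,F_k\otimes V).
\]
\end{lem}

\begin{proof}
Put
\[
\fr':=\bigoplus_{a>0,\,b>0}\fg_{a,b},\qquad\fw:=\ov\fv\oplus\fr',\qquad\fr:=\fv\oplus\fw.
\]
The subalgebras $\fr'\subset\fr$ are stable under conjugation. They are the complexified Lie algebras of unipotent Nash subgroups $R'\subset R$ of $G_s$. Both $\fr'$ and $\fw$ are ideals of $\fr$. The projection $\Lie(R)\to\fr/\fw=\fv$ identifies $R/R'$ with the complex unipotent group $\mathbf V$ with Lie algebra $\fv$, regarded as a real group. Under this identification, $\fv$ gives holomorphic vector fields on $\mathbf V$ and $\ov\fv$ gives antiholomorphic ones.

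We have $\fr\cap\fu=\fw$ and $\fr+\fu=\wt\fu$, so $\fu/\fw=\wt\fu/\fr$. The maps $\iota_k$ respect the Hochschild--Serre filtrations for $\fw\subset\fu$ and $\fr\subset\wt\fu$. On graded pieces they give
\begin{equation}\label{eq:graded}
\RC(\fw,W)\to\varprojlim_k\RC(\fr,F_k\otimes W),
\end{equation}
with $W=\wedge^p(\wt\fu/\fr)\otimes V$. We show that \eqref{eq:graded} is a quasi-isomorphism for every $W\in\Smod_R$.

Both sides are exact functors of $W$, with values in complexes concentrated in degrees $\geq0$. By dimension shifting, we may assume that $W=\CS(R,W_0)$ is free. By Lemmas \ref{lem:free} and \ref{lem:frechet}(d), the right hand side is then quasi-isomorphic to $\widehat F\hot W_0$, where $\widehat F:=\varprojlim F_k$. By Lemma \ref{lem:frechet}(c), it remains to show that
\begin{equation}\label{eq:moment}
\RC(\fw,\CS(R))\to\widehat F,\qquad\phi\mapsto\int_R\phi(r)\,r^{-1}\cdot1\,\dif r,
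\end{equation}
is a quasi-isomorphism.

The representation $\CS(R)$ of $R'$ is free. So integration along the fibers of $R\to\mathbf V$ is a quasi-isomorphism $\RC(\fw,\CS(R))\to\RC(\ov\fv,\CS(\mathbf V))$, and \eqref{eq:moment} factors through it. Take exponential coordinates $z_1,\dots,z_n$ on $\mathbf V$ with respect to a basis of $\fv$ consisting of eigenvectors of $\tau$. The right invariant antiholomorphic vector fields preserve the form $\dif\ov z_1\wedge\dots\wedge\dif\ov z_n$. They are related to the $\partial/\partial\ov z_j$ by a polynomial matrix with polynomial inverse. Contraction with this form thus identifies $\RC(\ov\fv,\CS(\mathbf V))$ with the Schwartz Dolbeault complex of $\C^n$, in reversed degrees.

The symmetrized monomials form a basis of $\RU(\fv)$ consisting of eigenvectors of $\tau$. In this basis, and up to nonzero constants, the map to $\widehat F$ sends $\phi\in\CS(\C^n)$ to its family of holomorphic moments $\int\phi(z)z^\beta\,\dif z$, $\beta\in\mathbb N^n$. Taking completed tensor powers, we are reduced to the exactness of
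\[
0\to\CS(\C)\xrightarrow{\ \partial/\partial\ov z\ }\CS(\C)\xrightarrow{\ \text{moments}\ }\C^{\mathbb N}\to0 .
\]
After Fourier transform, the first map becomes multiplication by $\ov\zeta$, and the second takes the Taylor series at $0$ modulo $\ov\zeta$. Exactness follows from Borel's lemma, since a Schwartz function that is flat at $0$ is divisible by $\ov\zeta$ in $\CS(\C)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Poincar\'e duality it suffices to consider either homology or cohomology in each assertion.

(b) A Harish-Chandra module for $L$ is a finite sum of eigenspaces of $\tau$. So Proposition \ref{prp:level} gives
\[
\RH_i(\wt\fu,F_k\otimes M^\infty)=\prod_\mu\bigl(\RH_i(\wt\fu,F_k\otimes M)_\mu\bigr)^\infty,
\]
compatibly with the transition maps. By Lemma \ref{lem:stable}, $\RH_i(\fu,M)_\mu$ is a Harish-Chandra module, and the $\mu$-th factor of this tower is eventually constant with value $(\RH_i(\fu,M)_\mu)^\infty$. In particular $\varprojlim^1$ of the tower vanishes. By Lemmas \ref{lem:complete} and \ref{lem:frechet}(d), the maps $\iota_k$ induce a continuous $L$-equivariant bijection
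\[
\RH_i(\fu,M^\infty)\to\prod_\mu\bigl(\RH_i(\fu,M)_\mu\bigr)^\infty .
\]
The target is Hausdorff, hence so is the source. Both are then Fr\'echet spaces, and the bijection is a homeomorphism.

(a) Conjugating by an element of $G$, we may assume that $\fq$ is special. The assertion for $M^\infty$ is then contained in (b). Let $M^\vee$ be the contragredient Harish-Chandra module. The cochain complex of $M^{-\infty}$ is the strong dual of $\RC(\fu,(M^\vee)^\infty)$, which is a complex of nuclear Fr\'echet spaces with closed images. Strong duality takes short exact sequences of such spaces to topologically exact sequences \cite[Section 26]{MV}. Therefore
\begin{equation}\label{eq:dual}
\RH^i(\fu,M^{-\infty})\cong\RH_i(\fu,(M^\vee)^\infty)'
\end{equation}
topologically, and this space is Hausdorff.

(c) Only the splitting remains to be proved. Let $s$ be the space of rapidly decreasing sequences. By the theorem of Vogt and Wagner \cite{VW}, \cite[Sections 30 and 31]{MV}, a short exact sequence of nuclear Fr\'echet spaces splits if its first term is a quotient of $s$ and its last term is a closed subspace of $s$.

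A principal series is finite-dimensional or isomorphic to $s$ as a Fr\'echet space. By the subrepresentation theorem and its dual, every Casselman--Wallach representation is both a closed subspace and a quotient of $s$. Hence the closed image $\Img\partial$ is a quotient of $s$, and $\RH_i(\fu,M^\infty)$ is a closed subspace of $s$. In each degree there is thus a continuous projection $\Ker\partial\to\Img\partial$. Averaging it over $K_L$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vogan}]
A $\theta$-stable parabolic subalgebra is very special, so the case $\alpha=\infty$ is Theorem \ref{main}(c). By \eqref{eq:dual}, the space $\RH^i(\fu,M^{-\infty})$ is the distribution globalization of $\RH_i(\fu,M^\vee)^\vee$. It remains to see that the natural map $\RH^i(\fu,M)\to\RH_i(\fu,M^\vee)^\vee$ is bijective. This is the algebraic duality of Bratten and Corti \cite{BC}; we recall an argument.

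The algebraic dual of $\RH_i(\fu,M^\vee)$ is $\RH^i(\fu,\prod_\lambda M(\lambda))$, where the $M(\lambda)$ are the $K^\circ$-isotypic components of $M$. So we must show that $\bigoplus_\lambda M(\lambda)\to\prod_\lambda M(\lambda)$ induces a bijection on each $K_L$-isotypic component of the $\fu$-cohomology. Use the Hochschild--Serre filtration for $\fu\cap\fk\subset\fu$, and filter its finite-dimensional coefficients by $K_L$-submodules so that $\fu\cap\fk$ acts trivially on the quotients. This reduces the assertion to the same one for $(\fu\cap\fk)$-cohomology. There it follows from Kostant's theorem, by which a given $K_L^\circ$-type occurs in $\RH^\bullet(\fu\cap\fk,M(\lambda))$ for only finitely many $\lambda$.
\end{proof}

\section{Arbitrary smooth representations}\label{sec:sharp}

In this section $\fq$ is $\theta$-stable. Let $I$ be the space of smooth complex densities on the compact manifold of minimal parabolic subalgebras of $\Lie(G)$. It belongs to $\Smod_G$ and has the infinitesimal character of the trivial representation. The group $K^\circ$ is transitive on this manifold. Let $v_0\in I$ be the unique $K^\circ$-invariant density of integral $1$.

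\begin{lem}\label{lem:density}
If $\fu\not\subset\fk$, then every $\fu$-invariant element of $I$ has integral $0$.
\end{lem}

\begin{proof}
Suppose that $v\in I$ is $\fu$-invariant with integral $1$. After averaging over $K_L$, it is annihilated by $\fq\cap\fk$, which is a parabolic subalgebra of $\fk$. The same holds for each $K^\circ$-isotypic component of $v$. So $v$ is $K^\circ$-invariant, and $v=v_0$.

Choose $0\neq Z\in\fu$ with $\theta(Z)=-Z$. Since $v_0$ is real, the real and imaginary parts of $Z$ annihilate it. One of them is a nonzero element $Z_0\in\Lie(G_s)$ with $\theta(Z_0)=-Z_0$. Choose a minimal parabolic subalgebra containing $Z_0$ for which $Z_0$ is dominant. The flow of $Z_0$ fixes the corresponding point of the manifold, and its Jacobian there is $e^{-2t\rho(Z_0)}$, where $\rho$ is the half sum of the positive restricted roots. As $\rho(Z_0)>0$ and $v_0$ vanishes nowhere, this is a contradiction.
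\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
If $\fu\subset\fk$, then $\fu$ is the nilpotent radical of the parabolic subalgebra $\fq\cap\fk$ of $\fk$. So (1) implies (2) by \cite[Theorem 1.1]{JSY}, applied to $K$. Clearly (2) implies (3).

Suppose that $\fu\not\subset\fk$. Define $T:\ell^2\to\ell^2$ by $T((y_n)_{n\geq1})=(y_n/n)_{n\geq1}$. Its image is dense and proper. Let $G$ act trivially on $\ell^2$, and put
\[
V:=\Bigl\{(\phi,y)\in(I\hot\ell^2)\oplus\ell^2:\int\phi=Ty\Bigr\}.
\]
This representation belongs to $\Smod_G$ and has the infinitesimal character of the trivial representation. For $z\in\ell^2$, the formula
\[
c_z(Z):=(Zv_0\otimes z,\,0),\qquad Z\in\fu,
\]
defines a $1$-cocycle with values in $V$, which depends continuously on $z$. We have $c_{Ty}=\dif(v_0\otimes Ty,y)$, so every $c_z$ lies in the closure of $\Img\dif$.

Conversely, suppose that $c_z=\dif(\phi,y)$. Then $\phi-v_0\otimes z$ is $\fu$-invariant, with integral $Ty-z$. Applying Lemma \ref{lem:density} to each coordinate gives $z=Ty$. So $c_z\notin\Img\dif$ when $z$ is outside the image of $T$, and $\RH^1(\fu,V)$ is not Hausdorff. Thus (3) implies (1).
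\end{proof}

\end{document}
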